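\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1.0in]{geometry}

\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{prop}{section}

\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{ex}[prop]{Example}

\newcommand{\brs}[1]{\left| #1 \right|}
\newcommand{\IP}[1]{\left< #1 \right>}
\newcommand{\del}{\partial}
\newcommand{\N}{\nabla}
\newcommand{\gL}{\Lambda}
\newcommand{\GG}{\mathcal G}
\newcommand{\FF}{\mathcal F}
\newcommand{\WW}{\mathcal W}
\newcommand{\LL}{\mathcal L}
\newcommand{\dd}{\mathfrak d}
\newcommand{\nn}{\mathfrak n}
\newcommand{\ee}{\mathfrak e}
\newcommand{\bF}{\mathbf F}
\newcommand{\bg}{\mathbf g}
\newcommand{\til}[1]{\widetilde{#1}}

\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\Rm}{Rm}
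\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Blowdown limits of generalized Ricci flow]{Blowdown Limits of Generalized
Ricci Flow and Pluriclosed Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} Streets and Tian showed that pluriclosed flow is gauge
equivalent to generalized Ricci flow, and used the resulting entropy to identify
noncollapsed blowdown limits.  Here we treat collapsed limits, in which the
torsion can survive.  On a closed manifold of any dimension, we prove that every
blowdown limit of a generalized Ricci flow with curvature $O(t^{-1})$ and
diameter $O(t^{1/2})$ is an expanding soliton with harmonic torsion.  It follows
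that the blowdown limits of such pluriclosed flows are expanding pluriclosed
solitons.  The proof rests on an entropy which is invariant under T-duality, and
on a second monotone quantity which is not.
\end{abstract}


\maketitle

\section{Introduction}

Let $M^n$ be a closed connected manifold with a Riemannian metric $g$ and a
closed three-form $H$, called the \emph{torsion}.  The \emph{generalized Ricci
flow} is the system
\begin{align} \label{GRF}
\del_t g = - 2 \Rc + \tfrac{1}{2} H^2, \qquad \del_t H = - d d^* H,
\end{align}
where $H^2_{ij} = H_{ipq} H_{jpq}$.  Streets and Tian \cite{ST} discovered that
the pluriclosed flow of Hermitian metrics becomes (\ref{GRF}) once it is pulled
back along the Lee vector field and time is rescaled.  It is therefore the
gradient flow of the lowest eigenvalue of a Schr\"odinger operator \cite{OSW},
and it inherits the expanding entropy of \cite{FIN, St}.  They used this entropy
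to show that noncollapsed blowdown limits are K\"ahler-Einstein.  However, the
basic non-K\"ahler immortal solutions, such as those on Kodaira and Inoue
surfaces \cite{Bo}, collapse and keep their torsion in the limit.  The purpose of
this paper is to determine the blowdown limits in the presence of collapse.

We consider solutions on $[0, \infty)$ which satisfy
\begin{align} \label{typeIII}
\brs{\Rm} \leq C_0 t^{-1}, \qquad \diam(M, g(t)) \leq C_0 t^{1/2} \qquad
\mbox{for } t \geq 1.
\end{align}
A \emph{blowdown limit} is a limit of the flows $\lambda_i^{-1} (g(\lambda_i t),
H(\lambda_i t))$ with $\lambda_i \to \infty$.  Following Lott \cite{Lo1} the
limit is taken on local covers, so it is an $n$-dimensional solution together
with a pseudogroup of symmetries.  Every sequence $\lambda_i \to \infty$ has a
subsequence for which the limit exists.  We call $(g, H)$ an \emph{expanding
soliton with harmonic torsion} if locally there is a vector field $Z$ with
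\begin{align} \label{soliton}
\Rc - \tfrac{1}{4} H^2 + \tfrac{1}{2} \LL_Z g + \tfrac{1}{2} g = 0, \qquad d^* H
= 0, \qquad \LL_Z H + H = 0.
\end{align}

For Ricci flow on three-manifolds, Lott \cite{Lo2} proved that (\ref{typeIII})
forces convergence to expanding solitons, using an entropy for flows with
abelian symmetry.  Boling \cite{Bo} proposed adapting that argument to
pluriclosed flow.  Gindi and Streets \cite{GS1} extended Lott's functionals to
(\ref{GRF}).  Collapse produces nilpotent symmetry, but their monotonicity
formulas need an abelian group, and they left the general case open.  Monotone
quantities have since been found for four-dimensional solutions with
three-dimensional nilpotent symmetry \cite{GS2}, and for invariant Ricci flows
with zero bundle curvature \cite{Gi}.  The homogeneous case is studied in
\cite{AL, FLS, FLS2}, and the torsion of algebraic solitons in \cite{CCZ}.  Our
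main theorem assumes no symmetry and holds in every dimension.

\begin{thm} \label{main} Let $(M^n, g(t), H(t))$ solve (\ref{GRF}) and satisfy
(\ref{typeIII}).  Then every blowdown limit is an expanding soliton with
harmonic torsion.  More precisely, there are integers $m + k = n$ and rational
numbers $x_1, \dots, x_k \in (-1,1)$, the same for all limits, with the
following properties.  At $t = 1$ the orbit space of the limit is a closed
$m$-dimensional orbifold $(B, g_B)$.  The limit is locally $U \times N$ with the
metric $g_B + G$, where $U$ is a chart of $B$, $N$ is a nilpotent Lie group,
$G = G(y)$, $y \in U$, is a family of left-invariant metrics, and $H$ is a fixed
left-invariant form on $N$.  Moreover:
\begin{enumerate}
\item $\det G$ is constant, $G$ is a harmonic map to $GL(k, \mathbb R)/O(k)$,
and
\begin{align} \label{HE}
\Rc_B - \tfrac{1}{4} \tr \left( G^{-1} \N G \otimes G^{-1} \N G \right) = -
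\tfrac{1}{2} g_B.
\end{align}
\item There is a derivation $D$ of the Lie algebra of $N$, symmetric for every
$G(y)$ and with eigenvalues $1 - x_i$, such that (\ref{soliton}) holds for the
generator $Z$ of the automorphisms $\exp(-sD/2)$.  The limit flow is $g(t) = t
g_B + G\, t^{1 - D}$, $H(t) = H$.
\end{enumerate}
\end{thm}

\noindent This gives sharp asymptotics on $M$ itself.

\begin{cor} \label{asymptotics} In the setting of Theorem \ref{main}, the
eigenvalues of $t g^{-1} \del_t g$ converge uniformly on $M$ to $1, \dots, 1,
x_1, \dots, x_k$.  Furthermore
\begin{align*}
t \brs{H}^2 \to 3 \sum_i x_i (1 - x_i), \qquad t \brs{d^* H} \to 0, \qquad
\frac{\log \Vol(g(t))}{\log t} \to \frac{1}{2} \Big( m + \sum_i x_i \Big).
\end{align*}
\end{cor}

\noindent For instance, a flat three-torus with constant $H \neq 0$ has $m = 0$,
$x_i = \frac{1}{3}$ and $t \brs{H}^2 \to 2$.  Theorem \ref{main} includes the
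case $H \equiv 0$.  The solitons arising there were studied by Lafuente and
Thompson \cite{LT}, who also refer to forthcoming results on collapsing Ricci
flows.  Our concern is with the torsion, and through it with complex geometry.
Let $\rho$ denote the Ricci form of the Bismut connection.

\begin{thm} \label{PCFthm} Let $\omega(t)$ solve the pluriclosed flow $\del_t
\omega = - \rho^{1,1}$ on a compact complex manifold, and suppose
(\ref{typeIII}) holds.  Then every limit of $t_i^{-1} \omega(t_i)$, $t_i \to
\infty$, is an expanding pluriclosed soliton with harmonic torsion.  That is,
$d^* H = 0$ and locally there is a real holomorphic vector field $Z'$ with
\begin{align*}
\rho^{1,1} + \omega = \LL_{Z'} \omega.
\end{align*}
On a complex surface, either the limit is K\"ahler-Einstein, or it is K\"ahler
with flat fibers over a two-dimensional orbifold, or its metric and torsion are
locally homogeneous.
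\end{thm}

As in \cite{ST}, we change gauge to expose a gradient flow, then
evaluate an expanding entropy on blowdown limits.  On a collapsed limit the mean
curvature of the orbits takes the place of the Lee field, and the Schr\"odinger
operator lives on the orbit space.  The obstacle is a term of the wrong sign,
made up of the bracket of the symmetry algebra $\nn$ and the torsion along the
orbits.  These two tensors form a single three-form on the double $\nn \oplus
\nn^*$.  We correct the entropy by a Busemann function on $O(k,k)/O(k) \times
O(k)$ attached to this three-form.  The idea of using such a function comes from
the work of Lauret \cite{La} and B\"ohm-Lafuente \cite{BL1, BL2} on Lie brackets.

The corrected entropy depends on the double but not on its splitting as $\nn
\oplus \nn^*$, which is to say that it is invariant under T-duality.  This has a
consequence with no counterpart for Ricci flow: solutions of constant entropy
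need not be self-similar (Example \ref{heteroclinic}).  We exclude them with a
second monotone quantity, and this is the source of the equation $d^* H = 0$.

The paper is organized as follows.  Section \ref{double} constructs the Busemann
function, and section \ref{limits} collects what we need about collapse.  In
section \ref{entropy} we prove the entropy formula, and in section
\ref{stationary} we analyze its equality case.  The theorems above are proved in
section \ref{convergence}, and section \ref{conclusion} contains closing
remarks.  All tensor norms are summed over all values of the indices.

\section{A Busemann function on the double} \label{double}

In this section we carry out the algebraic part of the argument.  The method is
that of Kempf \cite{Ke} and Lauret \cite{La}, applied to three-forms under
$O(k,k)$.

Let $V$ be a real vector space of dimension $k$, and give $\dd = V \oplus V^*$
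the pairing $\eta(v + \xi, w + \zeta) = \xi(w) + \zeta(v)$.  An inner product
$G$ and a two-form $b$ on $V$ define an inner product on $\dd$ by
\begin{align*}
\GG(v + \xi, v + \xi) = G(v,v) + G^{-1}(\xi - i_v b, \xi - i_v b).
\end{align*}
These inner products form the symmetric space $\mathcal S = O(k,k)/O(k) \times
O(k)$.  A tangent vector $A = \GG^{-1} \delta \GG$ is a $\GG$-symmetric,
$\eta$-skew endomorphism.  The geodesics are $\GG e^{sA}$, and we set
$\IP{A, A'} = \frac{1}{2} \tr A A'$.  At $b = 0$ we identify $A$ with the
two-tensor $\delta G + \delta b$ on $V$, which has the same norm and the same
operator norm.

A \emph{Witt basis} is a basis $\{e_i\}$ of $\dd$ with $\eta(e_i, e_j) =
\delta_{i^* j}$, for a free involution $i \mapsto i^*$ of the indices.  Each $A$
has an orthonormal Witt eigenbasis, with eigenvalues $a_{i^*} = - a_i$.  For a
three-form $\gamma$ on $\dd$ we have in this basis
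\begin{align} \label{gammanorm}
\brs{\gamma}^2_{\GG e^{sA}} = \sum e^{-s(a_i + a_j + a_l)} \gamma_{ijl}^2.
\end{align}
Thus $\brs{\gamma}^2$ is a convex function on $\mathcal S$, with differential
$\IP{A \cdot \gamma, \gamma}$ and Hessian $\brs{A \cdot \gamma}^2$.  For a
subspace $\mathfrak a \subset \dd$ the function $\log \det \GG|_{\mathfrak a}$ is
also convex, its Hessian being the squared norm of the block of $A$ from
$\mathfrak a$ to $\mathfrak a^{\perp}$.  In particular
\begin{align} \label{psi}
\psi := \log \det G = - \log \det \GG|_{V^*} \quad \mbox{has} \quad \grad \psi =
G, \quad \Hess \psi = - \brs{\delta b}^2.
\end{align}

Now let $V$ carry a nilpotent Lie bracket $\mu$ and a closed three-form $H$.
Their \emph{double} is the three-form $\gamma$ on $\dd$ whose only components
are
\begin{align*}
\gamma(v, w, z) = H(v, w, z), \qquad \gamma(v, w, \xi) = \xi(\mu(v,w)).
\end{align*}
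The formula $\eta([\cdot, \cdot], \cdot) = \gamma$ makes $\dd$ a nilpotent Lie
algebra, and $\brs{\gamma}^2 = 3 \brs{\mu}^2 + \brs{H}^2$ when $b = 0$.

\begin{defn} A \emph{weighting} of $\gamma$ is a Witt basis together with real
numbers $x_i = - x_{i^*}$ such that
\begin{align} \label{weighting}
x_i + x_j + x_l \geq 1 \quad \mbox{whenever} \quad \gamma_{ijl} \neq 0.
\end{align}
This condition depends only on the filtration $\dd_r = \mathrm{span}\{e_i : x_i
\leq r\}$.  We let $\ee = \ee(\gamma)$ be the infimum of $\frac{1}{2} \sum x_i^2$
over all weightings, and call a weighting \emph{optimal} if it attains $\ee$.
\end{defn}

Weightings exist: take a basis of $V$ adapted to the lower central series and
put $x_i = C - \deg e_i$ on it, with $C$ large.  A weighting and a point $\GG
\in \mathcal S$ determine a tangent vector $\gL$, namely the $\GG$-symmetric
operator with eigenvalues $x_i$ and filtration $\dd_r$.  Let $\gamma_0$ be the
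part of $\gamma$ for which (\ref{weighting}) is an equality in an eigenbasis of
$\gL$.  Let $\mathsf L$ be the group of $h \in O(\eta)$ which commute with $\gL$
and satisfy $\prod_r \brs{\det h_r}^r = 1$, where $h_r$ is the restriction to
the $r$-eigenspace.  Set
\begin{align*}
q = \inf_{h \in \mathsf L} \brs{h \cdot \gamma_0}^2.
\end{align*}
For rational weights $\mathsf L$ is algebraic and closed under transposition.
By \cite{RS}, $q$ is then a continuous function of $\gamma_0$, and $q = 0$ if
and only if $e^{sA} \cdot \gamma_0 \to 0$ for some symmetric $A$ in the Lie
algebra of $\mathsf L$.

\begin{lemma} \label{optimal} There is a unique optimal filtration, and its
weights lie in a finite set of rational numbers depending only on $k$.  If
$\gamma \neq 0$, a weighting is optimal if and only if $q > 0$.
\begin{proof} In a given basis, (\ref{weighting}) defines one of finitely many
rational polyhedra, and the point of each which is nearest the origin is
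rational.  Any two of our filtrations are split by a common Witt basis, so
uniqueness follows from the strict convexity of $\sum x_i^2$.

Suppose $x$ is optimal and $q = 0$.  In a suitable eigenbasis of $\gL$ there are
then weights $a \perp x$ with $a_i + a_j + a_l > 0$ on the support of
$\gamma_0$.  For small $c > 0$ and then small $\epsilon > 0$, the vector $(1 - c
\epsilon) x + \epsilon a$ satisfies (\ref{weighting}) and is shorter than $x$,
a contradiction.  Conversely, suppose $x$ is not optimal, and let $x'$ be the
optimal weights in a common basis.  Write $x' = c x + a$ with $a \perp x$.  Then
$c < 1$, so $a_i + a_j + a_l \geq 1 - c > 0$ on the support of $\gamma_0$.  On
the associated graded space, which we identify with $\dd$ using $\gL$, the
weights $a$ generate a subgroup of $\mathsf L$ contracting $\gamma_0$ to zero.
\end{proof}
\end{lemma}

\noindent From now on $\gL$, $\gamma_0$ and $q$ refer to the optimal filtration.
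We define
\begin{align*}
\beta(\gamma, \GG) = - \ee \log q,
\end{align*}
with $\beta = 0$ and $\gL = 0$ if $\gamma = 0$.  This number depends only on the
isomorphism class of $(\dd, \eta, \gamma, \GG)$.

\begin{lemma} \label{busemann} The function $\beta$ has the following
properties.
\begin{enumerate}
\item It is smooth and concave on $\mathcal S$, with $\grad \beta = \gL$ and
$\brs{\gL}^2 = \ee$.  Its Hessian vanishes on $A$ if and only if $[A, \gL] = 0$.
\item If $\gamma \neq 0$ then $q \leq \brs{\gamma}^2$, with equality when
$\gamma = \gamma_0$ and $\grad \brs{\gamma}^2$ is a multiple of $\gL$.
\item Fix $\GG$, and let $\gamma_j \to \gamma$ be doubles with $\ee(\gamma_j) =
\ee_*$.  Then either $\ee(\gamma) = \ee_*$, and $\beta$ and $\gL$ converge to
those of $\gamma$, or $\ee(\gamma) < \ee_*$ and $\beta(\gamma_j, \GG) \to +
\infty$.
\end{enumerate}
\begin{proof} We may assume $\ee > 0$.  Any $\GG' \in \mathcal S$ is the pullback
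of $\GG$ by some $p \in O(\eta)$ preserving the filtration.  Write the block
diagonal part of $p$ as $e^{s \gL/2} h$ with $h \in \mathsf L$.  Only this part
acts on $\gamma_0$, so $q$ is multiplied by $e^{-s}$ and $\beta$ increases by $s
\ee$.  If $r_1 < r_2 < \dots$ are the distinct weights, this says that up to a
constant
\begin{align*}
\beta = \tfrac{1}{2} \sum_j r_j \log \det \GG|_{\dd_{r_j}/\dd_{r_{j-1}}} = -
\tfrac{1}{2} \sum_j (r_{j+1} - r_j) \log \det \GG|_{\dd_{r_j}},
\end{align*}
where we used that $\det \GG$ is constant.  This proves (1).  The inequality in
(2) is clear.  In the stated case $\gamma$ is a critical point of the norm on
its $\mathsf L$-orbit, hence a minimum by (\ref{gammanorm}).  For (3), pass to a
subsequence along which the $\gL_j$ have fixed spectrum and converge, and rotate
so that they coincide.  The common operator defines a weighting of $\gamma$.
Now apply the continuity of $q$ and Lemma \ref{optimal}.
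\end{proof}
\end{lemma}

\begin{lemma} \label{gap} There is $\delta = \delta(k) > 0$ such that all
optimal weights satisfy $\brs{x_i} \leq 1 - \delta$.
\begin{proof} By finiteness it is enough to show that every positive weight $a$
is less than $1$.  Let $\gamma_*$ have minimal norm in the closure of $\mathsf L
\cdot \gamma_0$.  It is nonzero, it satisfies $\gL \cdot \gamma_* = - \gamma_*$,
and it defines a nilpotent Lie bracket.  The gradient of $\brs{\gamma_*}^2$
commutes with $\gL$ and is orthogonal to the Lie algebra of $\mathsf L$.  Hence
there is $c > 0$ with
\begin{align} \label{moment}
\IP{A \cdot \gamma_*, \gamma_*} = - c \IP{\gL, A} \quad \mbox{for all } A.
\end{align}
Let $e_i$ have weight $a$, and put $T = \ad e_i$ for this bracket.  If $T = 0$,
take $A$ to be $1$ on $e_i$, $-1$ on $e_{i^*}$ and zero on the other basis
vectors.  The left side of (\ref{moment}) is then nonnegative and the right side
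is $-ca$.  So $T \neq 0$.  We have $T \cdot \gamma_* = 0$ and $[\gL, T] = (a-1)
T$, so taking $A = [T^t, T]$ in (\ref{moment}) gives
\begin{align*}
\brs{T^t \cdot \gamma_*}^2 = \tfrac{c}{2} (1 - a) \tr (T^t T).
\end{align*}
If $a \geq 1$ then $T^t$ is a derivation.  In that case $[T^t, T] = \ad(T^t
e_i)$ is symmetric and nilpotent, hence zero.  Thus $T$ is normal and nilpotent,
hence zero, a contradiction.
\end{proof}
\end{lemma}

\section{Collapsed limits} \label{limits}

In this section we fix a solution satisfying (\ref{typeIII}) and describe the
space of its blowdown limits.  We may assume $M$ is oriented, because the
orientation cover has limits with the same local geometry and the same
infinitesimal symmetries.  Write $\square = \del_t - \Delta$.  Since $\square
\brs{H}^2 \leq C \brs{\Rm} \brs{H}^2 - \frac{3}{2n} \brs{H}^4$, we have
$\brs{H}^2 \leq C/t$.  The smoothing estimates (\cite{St}, \cite[Chapter
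5]{GFS}) then give scale invariant bounds on all derivatives of $\Rm$ and $H$
for $t \geq 2$.

\begin{lemma} \label{conjugate} There is a solution $u = e^{-f}$ on $M \times
[0, \infty)$ of the conjugate heat equation $\del_t u = - \Delta u + (R -
\frac{1}{4} \brs{H}^2) u$ such that $\osc f(t) \leq C$ and $\brs{\N^j f} \leq
C_j t^{-j/2}$ for $t \geq 4$, $j \geq 1$.
\begin{proof} Solve backwards from a constant of unit mass at a large time $T$.
On tangent balls of radius $c \sqrt{t}$ the rescaled equation is uniformly
parabolic.  By the diameter bound, a bounded number of applications of the
Harnack inequality gives $\max u(2t) \leq C \min u(t)$ for $1 \leq t \leq T/4$.
The mass is preserved, and volumes at comparable times are comparable.  Hence $u
\Vol(g(t))$ lies between two positive constants for $2 \leq t \leq T/8$.  Apply
interior estimates and let $T \to \infty$.
\end{proof}
\end{lemma}

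A \emph{model} $\bg = (X, \Gamma, g(t), H(t), f(t))$ consists of a solution of
these equations for $t > 0$ on an oriented $n$-manifold $X$, and a closed
pseudogroup $\Gamma$ preserving all the data, with compact connected orbit space
$B = X/\Gamma$.  Models are taken up to equivalence of pseudogroups, and $f$ up
to a constant.  Let $\sigma_s \bg$ be the rescaling with metric $e^{-s} g(e^s
t)$ and torsion $e^{-s} H(e^s t)$, and let $\bg^s$ be the corresponding
rescalings of our solution on $M$.  Convergence is that of \cite[\S 5]{Lo1}: on
a common $X$, the tensors converge smoothly and the one-jets of elements of the
pseudogroups converge in the Hausdorff sense.  By Lott's compactness theorem for
Riemannian groupoids and the Arzel\`a-Ascoli theorem, families of models with
the above bounds are sequentially precompact.

On such a family convergence is metrizable.  Indeed, let $\Fr X$ be the oriented
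frame bundle of $g(1)$, with its standard metric, and let $Y = \Fr X/\Gamma$.  A
model is determined by the compact metric space $Y$, the flows on $Y$ of the
standard horizontal and vertical fields, and the components of $\Rm(1)$, $g(t)$,
$H(t)$, $f(t)$ as functions on $Y$.  The Gromov-Hausdorff distance between these
decorated spaces induces the convergence.  Thus $\{\bg^s\}_{s \geq 0}$ has
compact metric closure $\mathcal X$.  Its set $\Omega$ of limit points as $s \to
\infty$ is compact and connected, and $\sigma_s$ is a continuous flow on
$\Omega$.

\begin{thm}[\cite{Fu, CFG, Lo1}] \label{structure} Let $\bg \in \Omega$.
\begin{enumerate}
\item The elements of $\Gamma$ near the identity are generated by a locally
constant sheaf $\nn$ of nilpotent Lie algebras of Killing fields, of dimension
$k = k(\bg)$.
\item $Y$ is a closed manifold of dimension $\dim \Fr X - k$, and it is the
Gromov-Hausdorff limit of the frame bundles.
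\item The monodromy of $\nn$ along any $\Gamma$-loop has integer characteristic
polynomial.
\end{enumerate}
\end{thm}

\noindent To see (3), recall from \cite[\S\S 2--4]{CFG} that the frame bundles
fiber over $Y$ with nilmanifold fibers and affine structure group.  The
right-invariant fields along the fibers are Killing for metrics asymptotic to
the given ones, and their monodromy preserves a lattice.  Since the fibers
shrink, these sheaves converge to a subsheaf of $\nn$, which is all of $\nn$ by
dimension.

In the same way, if $\bg_j \to \bg$ in $\Omega$ then limits of elements of
$\nn_j$ lie in $\nn$.  So $k$ is upper semicontinuous, and if $k(\bg_j) =
k(\bg)$ then $\nn_j \to \nn$ smoothly.  The spaces $Y$ and $B$ have bounded
diameter and curvature bounded below, since they are quotients by isometries.
Hence, when $k(\bg_j) = k(\bg)$, the Riemannian measures of $Y_j$ converge to
that of $Y$ \cite{BGP}.

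At time $1$, and at other times by scaling, each $p \in X$ gives two forms on
$\nn_p$,
\begin{align*}
G(K, K') = \IP{K, K'}(p), \qquad \til{G}(K,K') = G(K,K') + \IP{\N K, \N K'}(p).
\end{align*}
The second is the inner product of the lifts to $\Fr X$, and it is positive
definite.  We call $p$ \emph{regular} if $G$ is positive definite, and
\emph{singular} otherwise.  If $K(p) = 0$ then $\ad K$ is $\til{G}$-skew and
nilpotent, so $K$ is central.  By the slice theorem, near $p$ the singular set
is therefore the union of the fixed sets of the circles in a torus fixing $p$.
In normal coordinates this is a finite union of proper subspaces, each
containing the tangent space of the orbit.  In particular the regular set is
open and dense, and $\dim B = m := n - k$.

By Theorem \ref{structure} (3) the monodromy has determinant $\pm 1$.  Fix a
parallel density on $\nn$, and use it to define $\psi = \log \det G$ and
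$\til{\psi} = \log \det \til{G}$.  For a $\Gamma$-invariant function $h$ put
\begin{align*}
\int h\, dV = \int_Y h\, e^{\til{\psi}/2} dV_Y = c_B \int_B h\, e^{\psi/2} dV_B.
\end{align*}
The second equality is Fubini's theorem.  Here $c_B$ is the volume of $SO(n)$
divided by the order of a generic isotropy group.  As $\nn$ is unimodular, the
divergence theorem on $Y$ shows that invariant vector fields have divergence
with integral zero.  The last expression shows that $\del_t dV = - (R -
\frac{1}{4} \brs{H}^2) dV$.  We normalize $f$ so that $\nu = e^{-f} dV$ is a
probability measure.  Then $\frac{d}{dt} \int h\, d\nu = \int \square h\, d\nu$
for smooth invariant $h$, just as on a closed manifold.

\section{An expanding entropy for collapsed solutions} \label{entropy}

In this section we fix a model in $\Omega$ and construct its entropy.  Set
\begin{align*}
S^0 = \Rc - \tfrac{1}{4} H^2 + \tfrac{1}{2} d^* H, \qquad S = S^0 + \N^2 f +
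\tfrac{1}{2} i_{\N f} H.
\end{align*}
Writing $H(t) = H(1) + db(t)$, the flow is $\del_t (g + b) = - 2 S^0$.  Define
\begin{align*}
\FF = \int \left( R - \tfrac{1}{12} \brs{H}^2 + \brs{\N f}^2 \right) d\nu,
\qquad \WW_+ = t \FF - \int f\, d\nu + \tfrac{n}{2} \log t.
\end{align*}
For variations fixing $\nu$, and along the flow, one has respectively
\begin{align}
\delta \FF =&\ - \int \IP{S, \delta g + \delta b} d\nu, \label{variation}\\
t \frac{d \WW_+}{dt} =&\ \int \left( \tfrac{1}{2} \brs{2tS + g}^2 + \tfrac{t}{6}
\brs{H}^2 \right) d\nu. \label{Wplus}
\end{align}
These formulas are proved in \cite{OSW, St} (see also \cite[Chapter 6]{GFS})
from pointwise identities and the divergence theorem, so they hold on models.

We now work on the regular set.  Let $V$ be the tangent distribution of the
orbits, so that $g = g_B + G$.  Let $\mu$ be the bracket of $\nn$-invariant
vertical fields, and let $F$ be the curvature of the horizontal distribution.
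Let $H_j$ be the component of $H$ with $j$ vertical arguments, so that
\begin{align*}
\brs{H}^2 = \brs{H_0}^2 + 3 \brs{H_1}^2 + 3 \brs{H_2}^2 + \brs{H_3}^2.
\end{align*}
The invariant sections of $TX \oplus T^*X$ are closed under the Dorfman bracket
\begin{align*}
[v + \xi, w + \zeta] = [v,w] + \LL_v \zeta - i_w d\xi + i_w i_v H.
\end{align*}
Put $\dd = V \oplus V^*$.  For invariant sections $e_i$ of $\dd$ and invariant
horizontal fields $v, w$, define
\begin{align*}
\gamma(e_1, e_2, e_3) = \eta([e_1, e_2], e_3), \qquad \N_v e_1 = [v, e_1]_{\dd},
\qquad \bF(v,w) = [v,w]_{\dd}.
\end{align*}
Then $\gamma$ is the double of $(\mu, H_3)$.  The connection $\N$ preserves
$\eta$ and $V^*$, and by the Jacobi identity it preserves $\gamma$.  Hence $\ee$
is constant, and both $\beta$ and $\psi$ are invariant under parallel transport
when regarded as functions of $\GG = G \oplus G^{-1}$.  We also have
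\begin{align} \label{norms}
\brs{\N \GG}^2 = \brs{\N G}^2 + \brs{H_2}^2, \qquad \brs{\bF}^2 = \brs{F}^2 +
\brs{H_1}^2, \qquad \brs{\gamma}^2 = 3 \brs{\mu}^2 + \brs{H_3}^2.
\end{align}

Set $\varphi = f - \psi/2$.  Passing from $f$ to $\varphi$ is a change of gauge
by the mean curvature field $- \frac{1}{2} \N \psi$ of the orbits.  On invariant
functions $\Delta - \N f \cdot \N$ equals $\Delta_{\varphi} := \Delta_B - \N
\varphi \cdot \N$.  Let $\tau_{\varphi}(\GG)$ be the tension field of $\GG$ with
respect to $\Delta_{\varphi}$.  The next lemma puts the reduction of \cite{GS1}
in the $O(k,k)$-invariant form found by Kaloper and Myers \cite{KM}.

\begin{lemma} \label{reduction} The vertical part of $S$ is
\begin{align} \label{Svertical}
S_V = - \tfrac{1}{2} \tau_{\varphi}(\GG) + \tfrac{1}{4} \grad \brs{\bF}^2 +
\tfrac{1}{12} \grad \brs{\gamma}^2.
\end{align}
If $\bF = 0$ and $H_0 = 0$, the symmetric horizontal part of $S$ is $\Rc_B -
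\frac{1}{4} \IP{\N \GG, \N \GG} + \N^2 \varphi$.
\begin{proof} O'Neill's formula for nilpotent orbits reads
\begin{align*}
R = R_B - \tfrac{1}{4} \left( \brs{\N G}^2 + \brs{F}^2 + \brs{\mu}^2 + \brs{\N
\psi}^2 \right) - \Delta_B \psi.
\end{align*}
Combining this with (\ref{norms}) gives
\begin{gather} \label{scalar}
\begin{split}
R - \tfrac{1}{12} \brs{H}^2 + 2 \Delta f - \brs{\N f}^2 =&\ R_B + 2 \Delta_B
\varphi - \brs{\N \varphi}^2 - \tfrac{1}{12} \brs{H_0}^2\\
&\ - \tfrac{1}{4} \brs{\N \GG}^2 - \tfrac{1}{4} \brs{\bF}^2 - \tfrac{1}{12}
\brs{\gamma}^2.
\end{split}
\end{gather}
Vary $G$, and add to $H$ the differential of an invariant vertical two-form $b$,
with compact support in a chart of the base.  Keep $g_B$, $\varphi$ and the
horizontal distribution fixed.  The map $v + \xi \mapsto v + \xi + i_v b$ takes
the bracket twisted by $H + db$ to the bracket twisted by $H$.  It fixes
horizontal vectors and preserves $\dd$.  After applying it, $\gamma$, $\N$,
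$\bF$ and $H_0$ are therefore unchanged, and $\GG$ undergoes an arbitrary
variation in $\mathcal S$.  Integrating (\ref{scalar}) against $\nu$ and
comparing with (\ref{variation}) yields (\ref{Svertical}).  Varying $g_B$ with
$\nu$ fixed yields the second claim.
\end{proof}
\end{lemma}

\begin{prop} \label{subsolution} Let $\Theta = \psi - \beta$.  On the regular
set $\square \Theta = \frac{1}{3} \brs{H}^2 - Q$, where
\begin{align*}
Q = \tfrac{1}{3} \brs{H_0}^2 + \tfrac{1}{2} \GG((1 - \gL) \bF, \bF) +
\tfrac{1}{6} \sum (x_i + x_j + x_l - 1) \gamma_{ijl}^2 - \Hess \beta (\N \GG, \N
\GG).
\end{align*}
Each of the four terms of $Q$ is nonnegative.
\begin{proof} Let $P$ be $\psi$ or $\beta$.  Under an invariant variation
$(\delta g, d \delta b)$ of $(g,H)$, the change in $P$ is $\IP{\grad P, \delta g
+ \delta b}$.  We apply this to the flow, and to the diffeomorphisms generated by
$\N f$, for which $\delta g + \delta b = 2(S - S^0)$.  This gives
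\begin{align} \label{pairing}
- 2 \IP{S, \grad P} = \del_t P - \IP{\N f, \N P} = \square P + \Delta_{\varphi}
P.
\end{align}
The chain rule gives $\Delta_{\varphi} P = \IP{\grad P, \tau_{\varphi}(\GG)} +
\Hess P(\N \GG, \N \GG)$.  So by (\ref{Svertical}),
\begin{align*}
\square P = - \Hess P(\N \GG, \N \GG) - \tfrac{1}{2} \IP{\grad P, \grad
\brs{\bF}^2} - \tfrac{1}{6} \IP{\grad P, \grad \brs{\gamma}^2}.
\end{align*}
Using (\ref{gammanorm}), (\ref{psi}) and Lemma \ref{busemann}, we obtain
\begin{align*}
\square \psi =&\ \brs{H_2}^2 - \tfrac{1}{2} \left( \brs{F}^2 - \brs{H_1}^2
\right) + \tfrac{1}{2} \left( \brs{\mu}^2 + \brs{H_3}^2 \right)\\
=&\ \tfrac{1}{3} \brs{H}^2 - \tfrac{1}{3} \brs{H_0}^2 - \tfrac{1}{2} \brs{\bF}^2
+ \tfrac{1}{6} \brs{\gamma}^2,\\
\square \beta =&\ - \Hess \beta(\N \GG, \N \GG) - \tfrac{1}{2} \GG(\gL \bF, \bF)
+ \tfrac{1}{6} \sum (x_i + x_j + x_l) \gamma_{ijl}^2.
\end{align*}
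Subtracting gives the formula.  The signs follow from Lemma \ref{gap},
(\ref{weighting}) and Lemma \ref{busemann}.
\end{proof}
\end{prop}

Next we control $\Theta$ near the singular set.  On $\Fr X$ the action of $\nn$
is locally free, so the construction above applies there to the pullback of $H$.
It shows that $\gamma$ extends continuously to all of $X$ with constant
isomorphism type.  Let $\til{\beta}$ and $\til{\Theta} = \til{\psi} -
\til{\beta}$ be the continuous functions obtained by using $\til{G}$ in place of
$G$.  The gradient of $\Theta$ is $G - \gL$, whose symmetric part has
eigenvalues in $[\delta, 2]$ by Lemma \ref{gap}.  Integrating along the segment
from $G$ to $\til{G} \geq G$, we find
\begin{align} \label{comparison}
\delta (\til{\psi} - \psi) \leq \til{\Theta} - \Theta \leq 2 (\til{\psi} -
\psi).
\end{align}
Thus $\Theta \to - \infty$ at the singular set.  Also $\Theta \in L^1(\nu)$,
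because $\psi e^{\psi/2}$ is bounded and $B$ has finite volume.  We may
therefore define
\begin{align*}
\WW = \WW_+ + \tfrac{1}{2} \int \Theta\, d\nu - \tfrac{1}{2} (k - \ee) \log t.
\end{align*}
This does not depend on the choice of parallel density.  Scaling $(g,H)$ by $c$
adds $\frac{n}{2} \log c$ to $f$ and $(k - \ee) \log c$ to $\Theta$.  Hence, if
$\WW(\bg)$ denotes the value at $t = 1$, the value at time $e^s$ is
$\WW(\sigma_s \bg)$.

\begin{thm} \label{monotonicity} Along any model in $\Omega$,
\begin{align*}
t \frac{d \WW}{dt} \geq \frac{1}{2} \int \left( \brs{2tS + g_B + \gL}^2 + t Q
\right) d\nu.
\end{align*}
\begin{proof} Put $D = G - \gL$.  Let $\vartheta$ be smooth, convex, constant
near $- \infty$, and equal to the identity on $[-j, \infty)$.  Then
$\vartheta(\Theta)$ is smooth on $X$.  By (\ref{pairing}) and Proposition
\ref{subsolution},
\begin{align*}
- 2 \int \vartheta'(\Theta) \IP{S, D} d\nu = \frac{d}{dt} \int \vartheta(\Theta)
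\, d\nu = \int \square \vartheta(\Theta)\, d\nu \leq \int \vartheta'(\Theta)
\left( \tfrac{1}{3} \brs{H}^2 - Q \right) d\nu.
\end{align*}
Since $S$ and $D$ are bounded and $Q \geq 0$, we may let $j \to \infty$ to get
\begin{align*}
\frac{d}{dt} \int \Theta\, d\nu = - 2 \int \IP{S, D} d\nu, \qquad \int \left(
\IP{S,D} + \tfrac{1}{6} \brs{H}^2 \right) d\nu \geq \tfrac{1}{2} \int Q\, d\nu.
\end{align*}
Now $g = (g_B + \gL) + D$ and $\brs{g_B + \gL}^2 = m + \ee$, so
\begin{align*}
\brs{2tS + g}^2 = \brs{2tS + g_B + \gL}^2 + 4 t \IP{S, D} + k - \ee.
\end{align*}
Inserting these three facts in (\ref{Wplus}) gives the result.
\end{proof}
\end{thm}

\begin{lemma} \label{upperbound} There is a constant $C$ such that on $\Omega$,
\begin{align*}
\til{\beta} \geq - C, \qquad \WW \leq C - \log \Vol(Y) - \tfrac{1}{2} \min
\til{\beta}.
\end{align*}
\begin{proof} Killing fields satisfy $\N^2 K = \Rm * K$.  This bounds the
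$\til{G}$-norm of the bracket, and it bounds $\brs{\N \til{\psi}}$.  The first
claim follows from Lemma \ref{busemann} (2).  Normalize the density so that
$\max \til{\psi} = 0$.  Then $\int dV \geq c \Vol(Y)$, so $- f \leq C - \log
\Vol(Y)$ by Lemma \ref{conjugate}.  Finally, $\FF \leq C$, and $\Theta \leq -
\til{\beta}$ by (\ref{comparison}).
\end{proof}
\end{lemma}

\section{Stationary limits} \label{stationary}

We call $\bg \in \Omega$ \emph{stationary} if $2S + g_B + \gL = 0$ and $Q = 0$
on the regular set at $t = 1$.  In this section we determine the structure of
these models, and we show that their entropies form a null set.

\begin{prop} \label{rigidity} Let $\bg$ be stationary.  Then all points are
regular, and the following hold at $t = 1$.
\begin{enumerate}
\item $F = 0$, $H = H_3$ and $\gamma = \gamma_0$.  For horizontal $v$, the
endomorphism $\N_v \GG$ commutes with $\gL$ and annihilates $\gamma$.
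\item The functions $f$, $\psi$, $\beta$ and $\kappa := \IP{G, \gL}$ are
constant, $G$ is harmonic, and (\ref{HE}) holds.
\item $\WW = c(n, m, \ee) - \log \Vol(B)$, where $\Vol(B)$ is the orbifold
volume.
\end{enumerate}
\begin{proof} On the regular set, the symmetric part of $-2S$ is the identity on
horizontal vectors and is at most $1 - \delta$ on vertical vectors.  Since $S$
is smooth, the horizontal projection extends to a continuous projection $\Pi$ on
$X$, and $\Pi K = 0$ for all $K \in \nn$.  Suppose $K \neq 0$ vanishes at $p$.
As $K$ is central, the skew map $\N K(p) \neq 0$ kills the tangent space of the
orbit.  So some $w = \N_v K(p)$ is nonzero and normal to the orbit.  Since
$K(\exp(sv))/s \to w$, we have $\Pi w = 0$.  On the other hand, a geodesic
leaving the orbit normally stays orthogonal to $\nn$, and for a generic normal
direction it enters the regular set.  Thus $\Pi(p)$ fixes every normal vector.
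This contradiction shows that all points are regular, so $B$ is a closed
orbifold.

From $Q = 0$ we get $H_0 = 0$, $\bF = 0$, $\gamma = \gamma_0$ and $\Hess \beta
(\N \GG, \N \GG) = 0$.  By (\ref{Svertical}) we have $\tau :=
\tau_{\varphi}(\GG) = \gL + \frac{1}{6} \grad \brs{\gamma}^2$, and therefore
\begin{align*}
\Delta_{\varphi} \left( \brs{\gamma}^2 + 6 \beta \right) = 6 \brs{\tau}^2 +
\brs{\N \GG \cdot \gamma}^2.
\end{align*}
By the maximum principle $\tau = 0$ and $\N \GG \cdot \gamma = 0$.  Next,
$\Delta_{\varphi} \beta = 0$ and $\Delta_{\varphi} \psi = - \brs{H_2}^2$.  So
$\beta$ and $\psi$ are constant and $H_2 = 0$.  The Hessians of $\beta$ and
$\psi$ are semidefinite and vanish on $\N \GG$, so $\kappa = \IP{\grad \psi,
\grad \beta}$ is constant as well.

Let $\Sigma$ be the left side of (\ref{HE}).  Lemma \ref{reduction} gives
$\Sigma + \N^2 \varphi = - \frac{1}{2} g_B$.  Taking the divergence and using
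$\tau = 0$ shows that $\tr \Sigma + \brs{\N \varphi}^2 + \varphi$ is constant.
Subtracting the trace shows that $\Delta_B \varphi - \brs{\N \varphi}^2 -
\varphi$ is constant.  Comparing the maximum and minimum of $\varphi$, we see
that $\varphi$ is constant.  This proves (1) and (2).

Finally, $\grad \brs{\gamma}^2 = - 6 \gL$, and pairing with $\gL$ gives
$\brs{\gamma}^2 = 6 \ee$.  Thus $\beta = - \ee \log (6 \ee)$ by Lemma
\ref{busemann} (2), and $\FF = - \frac{1}{2}(m + \ee)$ by (\ref{scalar}).  As
$\WW = \FF - \varphi - \frac{1}{2} \beta$ and $\nu$ has mass one, (3) follows.
\end{proof}
\end{prop}

\begin{prop} \label{sard} The values of $\WW$ on the stationary models in
$\Omega$ form a set of Lebesgue measure zero.
\begin{proof} Regard $B = Y/SO(n)$ as a possibly ineffective orbifold.  As $F =
0$, the vertical bundle $V$ is a flat bundle over $B$ whose holonomy is the
monodromy of $\nn$.  By Theorem \ref{structure} its character takes integer
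values.  The holonomy is also semisimple.  Indeed, let $V'$ be a flat subbundle.
Since $G$ is harmonic, the globally defined one-form $d \log \det G|_{V'}$ has
divergence equal to the squared norm of the off-diagonal block of $\N G$.
Integrating, this block vanishes, so $(V')^{\perp}$ is flat.  Hence $V$ is
determined by its character.  There are countably many closed orbifolds, and
their fundamental groups are finitely generated.  So only countably many pairs
$(B, V)$ occur.

Fix one such pair with $m > 0$.  By Proposition \ref{rigidity} it suffices to
show that the volumes of the solutions $(g_B, G)$ of (\ref{HE}) with $G$
harmonic form a null set.  These solutions are critical points of
\begin{align*}
\mathcal E(g_B, G) = \int_B \left( R_B - \tfrac{1}{4} \brs{\N G}^2 +
\tfrac{m-2}{2} \right) dV_B,
\end{align*}
with critical value $- \Vol(B)$.  We use Koiso's finite dimensional reduction
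\cite{Ko}, in a Sobolev space of high order.  Fix a solution $(g_0, G_0)$.  By
the slice theorem \cite{Eb}, whose proof applies to orbifolds, every nearby
solution is diffeomorphic to a nearby solution with $\mathrm{div}_{g_0} g_B =
0$.  With this gauge condition the linearized system has injective symbol, hence
finite dimensional kernel and closed range.  Project the equations to this range
and apply the implicit function theorem.  We obtain a finite dimensional smooth
manifold which contains all nearby gauge-fixed solutions.  They are critical
points of the restriction of $\mathcal E$, so their volumes form a null set by
Sard's theorem.  By separability, countably many such neighborhoods cover all
solutions.
\end{proof}
\end{prop}

Stationary models need not be solitons, and the next lemma measures the failure.

\begin{lemma} \label{kappa} Suppose $\sigma_s \bg$ is stationary for all $s$.
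Then
\begin{align*}
\frac{d}{ds} \kappa(\sigma_s \bg) = - t^2 \brs{d^* H}^2, \qquad t = e^s.
\end{align*}
If $d^* H = 0$ then $\kappa$ belongs to a finite set depending only on $k$.
\begin{proof} Since $f$ is constant in space, $t \del_t (g + b) = g_B + \gL$.
In particular the skew part of the two-tensor $\gL$ is $- t d^* H$.  As a
function of $s$, the inner product $\GG$ follows a gradient line of $\beta$,
which is the geodesic $\GG e^{s \gL}$.  Along it $\kappa = d \psi/ds$, so the
formula follows from (\ref{psi}).  If $d^* H = 0$ then the operator $\gL$
preserves $V$, and $\kappa$ is a sum of $k$ optimal weights.
\end{proof}
\end{lemma}

\begin{ex} \label{heteroclinic} On the product of the Heisenberg group with
$\mathbb R$, take a left-invariant coframe with $de^3 = e^{12}$ and the other
$e^i$ closed.  With $r = t^{1/3}$, a direct computation shows that
\begin{align*}
g = r \left( (e^1)^2 + (e^2)^2 \right) + \frac{(e^3)^2}{3(1 + r)} + \frac{r
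(e^4)^2}{1 + r}, \qquad H = \frac{e^{124}}{\sqrt{3} (1 + r)}
\end{align*}
solves (\ref{GRF}) for $t > 0$.  Its double is decomposable with isotropic
support, $\ee = \frac{1}{3}$, and $t \brs{\gamma}^2 = 2$.  It satisfies the
stationary equations at every scale.  However, $t \brs{H}^2 = 2/(1 + r)$ is not
constant.  The solution runs from the flat soliton with constant torsion, as $t
\to 0$, to its T-dual, the torsion-free Heisenberg soliton, as $t \to \infty$.
\end{ex}

\section{Convergence theorems} \label{convergence}

In this section we prove the results stated in the introduction.  The entropy is
monotone on each limit, but the symmetry algebra could change from one limit to
another.  Our first task is to show that its dimension does not.  Let $\Omega_0
\subset \Omega$ be the closed invariant set on which $k$ is maximal, and let
$m_0$ be the corresponding dimension of $B$.

\begin{lemma} \label{forward} If $\bg \in \Omega_0$, then every limit of
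$\sigma_s \bg$ as $s \to \infty$ is stationary, and all points of $\bg$ are
regular.
\begin{proof} The function $\Vol(Y)$ is continuous and positive on the compact
set $\Omega_0$.  By Lemma \ref{upperbound} and Theorem \ref{monotonicity},
$\WW(\sigma_s \bg)$ is bounded above and nondecreasing.  Let $\sigma_{s_j} \bg
\to \bg' \in \Omega_0$.  If $\ee(\bg') < \ee(\bg)$, then $\til{\beta} \to +
\infty$ uniformly by Lemma \ref{busemann} (3).  This would force $\WW \to -
\infty$, so $\ee(\bg') = \ee(\bg)$.  Therefore $\gL$, and with it the integrand
in Theorem \ref{monotonicity}, converges locally uniformly on the regular set of
$\bg'$.  The measures converge as well.  Since the increase of $\WW$ on $[s_j,
s_j + 1]$ tends to zero, Fatou's lemma shows that $\bg'$ is stationary.

If a nonzero $K \in \nn$ vanished at $p$, we could normalize $\brs{\N K}(p) = 1$
at each scale and pass to the limit.  This would give a singular point of
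$\bg'$, contrary to Proposition \ref{rigidity}.
\end{proof}
\end{lemma}

\begin{prop} \label{dimension} We have $\Omega = \Omega_0$.
\begin{proof} Suppose not, so that $m_0 < n$.  Let $\lambda_1 \geq \dots \geq
\lambda_n$ be the eigenvalues of $g^{-1} \del_t g$ at $t = 1$.  Define a
continuous function on $\mathcal X$ by
\begin{align*}
\ell = \max_{X} \max_{j > m_0} \sum_{i \leq j} (\lambda_i - 1).
\end{align*}
By Proposition \ref{rigidity} and Lemma \ref{gap}, $\ell \leq - \delta$ on the
stationary models in $\Omega_0$.  So by Lemma \ref{forward}, each $\bg \in
\Omega_0$ has some $L \geq 1$ with $\int_0^L \ell(\sigma_s \bg)\, ds < -1$.  By
compactness there are $\epsilon > 0$ and $L_0$ such that this holds, with $L
\leq L_0$, for every $\bg$ within distance $\epsilon$ of $\Omega_0$.  We take
$\epsilon$ so small that some point of $\Omega$ is farther than $\epsilon$ from
$\Omega_0$.

Choose $a_j \to \infty$ with $\mathrm{dist}(\bg^{a_j}, \Omega_0) \to 0$, and let
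$b_j > a_j$ be the first time at which the distance equals $\epsilon$.  As
$\Omega_0$ is invariant, $b_j - a_j \to \infty$.  A limit $\bg$ of $\bg^{b_j}$
therefore lies outside $\Omega_0$, while $\sigma_s \bg$ is within $\epsilon$ of
$\Omega_0$ for all $s \leq 0$.  Dividing $[-T, 0]$ into intervals as above, we
find
\begin{align*}
\int_{-T}^0 \ell(\sigma_s \bg)\, ds \leq C - T/L_0.
\end{align*}
The orbit space of $\bg$ has dimension $m > m_0$.  Let $v(s) > 0$ be the
$m$-dimensional volume of the orbit space of $\sigma_s \bg$.  The trace of
$g^{-1} \del_t g$ on the horizontal space is at most $\lambda_1 + \dots +
\lambda_m$, so $(\log v)' \leq \frac{1}{2} \ell(\sigma_s \bg)$.  Thus $v(-T) \to
\infty$.  This is impossible, as the orbit spaces have bounded diameter and
curvature bounded below.
\end{proof}
\end{prop}

\noindent We also need a standard fact about limit sets (cf. \cite[\S 6]{Be}).

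\begin{lemma} \label{lyapunov} Let $\Phi : \Omega \to \mathbb R$ be continuous
and nondecreasing along $\sigma_s$.  Call $c$ critical if $\Phi \equiv c$ on
some segment $\{\sigma_s \bg : 0 \leq s \leq L\}$ with $L > 0$.  If the critical
values have empty interior, then $\Phi$ is constant.
\begin{proof} Extend $\Phi$ continuously to $\mathcal X$.  If it is not constant
on $\Omega$, choose a noncritical $c$ strictly between its minimum and maximum
there.  Then there are $s_j < b_j$ tending to infinity such that
$\Phi(\bg^{s_j}) = c$, $\Phi(\bg^s) \leq c$ on $[s_j, b_j]$, and
$\Phi(\bg^{b_j}) \to \min_{\Omega} \Phi$.  By uniform continuity $b_j - s_j \geq
L > 0$.  A limit $\bg$ of $\bg^{s_j}$ has $\Phi(\bg) = c$ and $\Phi(\sigma_s
\bg) \leq c$ on $[0, L]$.  By monotonicity $c$ is critical, a contradiction.
\end{proof}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}] By Proposition \ref{dimension} and
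Lemma \ref{forward}, $k$ is constant on $\Omega$ and no limit has singular
points.  Let $\ee_*$ be the largest of the finitely many values of $\ee$ on
$\Omega$.  Define $\Phi = e^{\WW}$ where $\ee = \ee_*$, and $\Phi = 0$
elsewhere.

We claim that $\Phi$ is continuous.  By Lemma \ref{busemann} (3) the set $\{\ee
< \ee_*\}$ is closed, so consider $\bg_j \to \bg$ with $\ee(\bg_j) = \ee_*$.  If
$\ee(\bg) = \ee_*$, the integrands defining $\WW$ converge uniformly and the
measures converge.  If $\ee(\bg) < \ee_*$, then $\WW(\bg_j) \to - \infty$ by
Lemmas \ref{busemann} (3) and \ref{upperbound}.  This proves the claim.

By Theorem \ref{monotonicity}, $\Phi$ is nondecreasing, and its positive
critical values are attained at stationary models.  These values form a null set
by Proposition \ref{sard}.  So $\Phi$ is a positive constant by Lemma
\ref{lyapunov}, and every model in $\Omega$ is stationary.

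Now $\kappa = - 2 (R - \frac{1}{4} \brs{H}^2) - m$ is a continuous function on
$\Omega$.  By Lemma \ref{kappa}, $- \kappa$ is nondecreasing and has finitely
many critical values.  Applying Lemma \ref{lyapunov} a second time, $\kappa$ is
constant.  Hence $d^* H = 0$ on every limit.

Fix a limit.  Since $F = 0$, it is locally $U \times N$ with $g = g_B + G$, and
$H$ is a fixed left-invariant form because $H = H_3$ and $\gamma$ is parallel.
Item (1) is contained in Proposition \ref{rigidity}.  The operator $\gL$ now
preserves $V$.  Let $x_1, \dots, x_k$ be its eigenvalues there, and put $D = 1 -
\gL|_V$.  This endomorphism is constant over $U$, because the filtration is
parallel and $\N \GG$ commutes with $\gL$.  The equation $\gamma = \gamma_0$
says that $D$ is a derivation and that $D \cdot H = - 2H$.  Hence the generator
$Z$ of $\exp(-sD/2)$ satisfies
\begin{align*}
\LL_Z g = - G(D \cdot, \cdot), \qquad \LL_Z H = - H.
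\end{align*}
Together with $2 S^0 = - g_B - \gL$, this is (\ref{soliton}).  Integrating $t
\del_t g = g_B + \gL$ and $\del_t H = 0$ gives the stated form of the flow.
Finally, the spectrum $(1, \dots, 1, x_1, \dots, x_k)$ of $g^{-1} \del_t g$ at
$t = 1$ is a continuous function on the connected set $\Omega$ with finitely
many values.  It is therefore the same for all limits.
\end{proof}

\begin{proof}[Proof of Corollary \ref{asymptotics}] On each limit $Q = 0$ and
$\Theta$ is constant in space.  So Proposition \ref{subsolution} gives
\begin{align*}
\tfrac{t}{3} \brs{H}^2 = t \del_t \Theta = \IP{G - \gL, \gL} = \sum x_i (1 -
x_i).
\end{align*}
Thus each pointwise quantity in the statement has the asserted value on all of
$\Omega$, and uniform convergence follows by compactness.  The volume growth
follows by integrating the trace of $g^{-1} \del_t g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{PCFthm}] Write the Bismut connection as $\N
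+ \frac{1}{2} H$, and let $\theta$ be the Lee form.  By \cite[\S 6]{ST}, after
pulling back by a family of diffeomorphisms, $(g(2t), H(2t))$ solves
(\ref{GRF}).  The bounds (\ref{typeIII}) are unaffected, so Theorem \ref{main}
applies.  The complex structures are Bismut parallel, so they subconverge to a
$\Gamma$-invariant complex structure $J$ for which the limit is pluriclosed.  We
first scale the limit so that (\ref{soliton}) holds.  Recall the identities
(\cite[\S 6]{ST}, \cite[Proposition 8.10]{GFS})
\begin{align*}
\rho^{1,1}(\cdot, J \cdot) = \Rc - \tfrac{1}{4} H^2 + \tfrac{1}{2}
\LL_{\theta^{\sharp}} g, \qquad \rho^{2,0+0,2}(\cdot, J \cdot) = \tfrac{1}{2}
\left( d \theta - d^* H - i_{\theta^{\sharp}} H \right).
\end{align*}
Since $\rho + d d^* \omega$ is the Chern-Ricci form, which has type $(1,1)$, we
also have $\rho^{2,0+0,2}(\cdot, J \cdot) = (d\theta)^{2,0+0,2}$.  As $d^* H =
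0$, it follows that $d \theta + i_{\theta^{\sharp}} H$ has type $(1,1)$.  Put
$Z' = \theta^{\sharp} - Z$.  Then
\begin{align} \label{PCFsoliton}
2 \rho^{1,1}(\cdot, J \cdot) + g = \LL_{Z'} g.
\end{align}

We check that $Z'$ is holomorphic, as is done for steady solitons in \cite{SU}.
Since $J$ is Bismut parallel, $\LL_{Z'} J = 0$ if and only if the bilinear form
\begin{align*}
\LL_{Z'} g + d (Z')^{\flat} + i_{Z'} H
\end{align*}
is $J$-invariant.  Its symmetric part is $J$-invariant by (\ref{PCFsoliton}).
Along $U \times \{1\}$ the field $Z$ vanishes and $\N Z = - D/2$ is symmetric.
There the skew part equals $d \theta + i_{\theta^{\sharp}} H$, which is
$J$-invariant.  A left translation changes $Z$ by an element of $\nn$, and
elements of $\nn$ are holomorphic.  Hence $\LL_{Z'} J = 0$ everywhere.  The
limit of $t_i^{-1} \omega(t_i)$ is half of the metric just considered, so
(\ref{PCFsoliton}) is the asserted equation.

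Finally, let $n = 4$.  If $m \geq 2$ then $k \leq 2$, so $H = H_3 = 0$ and the
limit is K\"ahler.  For $m = 4$ it is Einstein, and for $m = 2$ its fibers are
flat.  For $m = 3$ the function $G$ is constant and $B$ is Einstein, so the limit
is locally homogeneous.  For $m = 1$ we have $G(y) = G(0) e^{yA}$, where by
Proposition \ref{rigidity} (1) the map $A$ is a derivation annihilating $H$.
Translation in $y$, combined with the automorphisms generated by $A$, then
preserves $(g, H)$.  So the limit is locally homogeneous, as it also is for
$m = 0$.
\end{proof}

\section{Conclusion} \label{conclusion}

Under the bounds (\ref{typeIII}), the torsion of a generalized Ricci flow
persists at the scale of the curvature only along the collapsing directions, and
there it becomes harmonic.  In particular, if $t \brs{H}^2$ does not tend to
zero then at least three dimensions collapse.  For a pluriclosed flow with $k
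\leq 2$, every blowdown limit is K\"ahler.

We have not shown that the blowdown limit is unique.  The proof shows that $m$,
the numbers $x_i$ and the entropy are the same for all limits, but it leaves
room for a drift along a family of solutions of (\ref{HE}).  We have also
assumed (\ref{typeIII}) throughout.  For pluriclosed flow, Theorem \ref{PCFthm}
reduces the convergence to solitons on a given complex manifold to proving these
two estimates.

\end{document}
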